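\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\C}{\mathcal{C}}
\newcommand{\HC}{{\downarrow}\mathcal{C}}
\newcommand{\Age}{\operatorname{Age}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\co}[1]{\overline{#1}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}

\title{Well-quasi-ordered classes of finite relational structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
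\maketitle

\begin{abstract}
We consider classes of finite structures, over any finite relational signature, whose elements carry labels. We prove that a class that is well-quasi-ordered by embeddings with two labels, even two comparable ones, is well-quasi-ordered with labels from any well-quasi-order. It remains so after a suitable linear order is added to each of its members. This settles two conjectures of Pouzet, previously known for hereditary classes of graphs, in all arities and without assuming heredity. We also prove that every hereditary well-quasi-ordered class is monadically dependent, as conjectured for graphs by Dumas and Lopez. Finally, we characterise the hereditary labelled-well-quasi-ordered classes as the finite unions of ages of monadically dependent structures that are finite or $\omega$-categorical.
\end{abstract}

\section{Introduction}

A quasi-order is a \emph{well-quasi-order} (wqo) if every infinite sequence $x_0,x_1,\dots$ has $x_i\le x_j$ for some $i<j$. The theorems of Higman on words \cite{Hig52} and of Kruskal on trees \cite{Kru60} owe much of their usefulness to the fact that they allow labels from an arbitrary wqo. It is natural to ask which classes of finite structures behave in the same way.

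Let $\C$ be a class of finite relational structures and $(Q,\le)$ a quasi-order. Label the elements of the members of $\C$ by elements of $Q$ in all possible ways, and compare the results by embeddings that do not decrease labels. If this gives a wqo, then $\C$ is \emph{$(Q,\le)$-wqo}. The class is \emph{$k$-wqo} if this holds for an antichain of size $k$, and \emph{$\forall$-wqo} if it holds for every wqo. It is \emph{orderably $\forall$-wqo} if each member can be given a linear order so that the resulting class is $\forall$-wqo. Finally, it is \emph{wqo with $k$ constants} if the pairs $(A,\bar a)$ with $A\in\C$ and $\bar a\in A^k$ are wqo under embeddings that preserve the tuple.

\begin{example}
Finite linear orders are $\forall$-wqo by Higman's lemma. Finite paths are wqo, but naming their endpoints produces an infinite antichain. Hence one label does not imply two.
\end{example}

The following conjectures are due to Pouzet. The first goes back to 1972 \cite{Pou72a}; see \cite[Problems 9 and 12]{Pou24} for both.

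\begin{conjecture}\label{conj:pouzet}
Let $\C$ be a hereditary class of finite relational structures. If $\C$ is $2$-wqo, then it is $\forall$-wqo. If $\C$ is $\forall$-wqo, then it is orderably $\forall$-wqo.
\end{conjecture}

Progress has so far concentrated on graphs. After work of Daligault, Rao and Thomass\'e \cite{DRT10} and of Lopez \cite{Lop25}, Dumas and Lopez \cite{DL26} proved both statements for images of $\mathsf{MSO}$-interpretations from trees to graphs, where they also obtained decidability, and for hereditary graph classes of bounded clique-width. Duron, M\"ahlmann and Toru\'nczyk \cite{DMT26} then showed that hereditary $2$-wqo graph classes are monadically dependent and have bounded clique-width. This settled Conjecture~\ref{conj:pouzet} for graphs. Their proof uses the structure theory of monadically dependent graph classes, and they leave open whether heredity is needed.

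Less was known in higher arity. Extending a question of Macpherson \cite{Mac11}, Braunfeld and Laskowski \cite[Conjecture 1]{BL21} conjectured that three properties of a homogeneous $\omega$-categorical structure are equivalent: monadic dependence, having a wqo age, and having an age of at most exponential growth. They proved that the third implies the first. Their claim that a $4$-wqo age forces monadic dependence was later withdrawn \cite{BL24}.

\paragraph{Contributions.}
Our main result proves Conjecture~\ref{conj:pouzet} for every finite signature, with no assumption of heredity or bounded width. We write $\HC$ for the hereditary closure of $\C$. A countable structure is \emph{oligomorphic} if it is finite or $\omega$-categorical.

\begin{theorem}\label{thm:main}
Let $\C$ be any class of finite structures over a finite relational signature. The following are equivalent:
\begin{enumerate}
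\item\label{it:chain} $\C$ is wqo with labels from the chain $0<1$;
\item\label{it:two} $\C$ is $2$-wqo;
\item\label{it:all} $\C$ is $\forall$-wqo;
\item\label{it:order} $\C$ is orderably $\forall$-wqo;
\item\label{it:const} $\HC$ is wqo with $k$ constants for every $k\ge0$;
\item\label{it:ages} $\HC$ is a finite union of ages of monadically dependent oligomorphic structures.
\end{enumerate}
\end{theorem}

The theorem is also new for graphs. It removes heredity from the result of \cite{DMT26}, and the sufficiency of items~\ref{it:chain} and~\ref{it:const} was conjectured in the concluding section of \cite{DL26}. One step of the proof needs no labels at all, and settles another conjecture from that section.

\begin{theorem}\label{thm:dep}
Every hereditary wqo class of finite structures over a finite relational signature is monadically dependent.
\end{theorem}

We also obtain tree decompositions of bounded width, in a sense defined in Section~\ref{sec:prelim}. As a consequence, the conjecture of Braunfeld and Laskowski holds over finite signatures.

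\begin{corollary}\label{cor:width}
A class satisfying the conditions of Theorem~\ref{thm:main} has bounded width (bounded clique-width, for graphs), and has $2^{O(n)}$ members of size $n$ up to isomorphism. For an $\omega$-categorical structure $M$ over a finite relational signature, the following are equivalent: $M$ is monadically dependent; its age is wqo; its age is $\forall$-wqo; its age has at most exponential growth.
\end{corollary}

The decision procedure of \cite{DL26} extends to all arities. Finiteness of the signature can be dropped at the cost of one more label.

\begin{theorem}\label{thm:decide}
Given an $\mathsf{MSO}$-interpretation from finite trees to structures over a finite relational signature, one can decide whether its image satisfies the conditions of Theorem~\ref{thm:main}.
\end{theorem}

\begin{theorem}\label{thm:infinite}
Over an arbitrary relational signature, a class of finite structures that is wqo with labels from the chain $0<1<2$ is orderably $\forall$-wqo.
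\end{theorem}

The route through monadic dependence and bounded width is that of \cite{DMT26}, but we use no result of \cite{DL26} or \cite{DMT26}. The main difference is that we decompose a single $\omega$-categorical limit of the class. Apart from standard facts, the proof of Theorem~\ref{thm:main} relies only on two characterisations of monadic dependence by Braunfeld and Laskowski, stated as Facts~\ref{fact:precode} and~\ref{fact:DT}.

\paragraph{Outline.}
Section~\ref{sec:prelim} fixes definitions. Section~\ref{sec:limit} constructs the limit structure, and Section~\ref{sec:bad} proves Theorem~\ref{thm:dep}. Section~\ref{sec:width} shows that the limit has decompositions of bounded width, and Section~\ref{sec:wqo} turns these into well-quasi-orders. Section~\ref{sec:char} assembles the results, and Section~\ref{sec:concl} discusses what remains open.

\section{Preliminaries}\label{sec:prelim}

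\subparagraph{Structures.}
Except in the proof of Theorem~\ref{thm:infinite}, we fix a finite relational signature and an integer $r\ge2$ bounding its arities. Equalities count as atomic formulas. We identify a subset of a structure with the substructure it induces. The \emph{age} $\Age(M)$ is the class of finite structures that embed into $M$, and $\HC$ is the union of the ages of the members of $\C$. A class is \emph{hereditary} if $\C=\HC$. A \emph{$k$-pointed} structure is a pair $(A,\bar a)$ with $\bar a\in A^k$.

\subparagraph{Well-quasi-orderings.}
An infinite sequence is \emph{bad} if it has no $i<j$ with $x_i\le x_j$. Finite unions and products of wqos are wqos, and every infinite sequence in a wqo has an infinite increasing subsequence. Every wqo is a finite union of \emph{directed} subsets, that is, nonempty subsets containing an upper bound for any two of their elements.

\subparagraph{Cuts.}
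Fix a structure $M$, and write $\co X=M\setminus X$. For tuples of the same length, $\bar x\sim_E\bar x'$ means that they satisfy the same atomic formulas with parameters in $E$. This is decided by their subtuples of length at most $r$.

For disjoint $X,Y\subseteq M$, let $\rk(X,Y)$ be the number of $\sim_Y$-classes in $X^{\le r}$, the empty tuple included. It is monotone in both arguments. The \emph{rank} of $X$ in $M$ is $\rk(X)=\rk(X,\co X)$. A set $P\subseteq X$ \emph{represents} $X$ if $P^{\le r}$ meets every $\sim_{\co X}$-class of $X^{\le r}$. A set $S\subseteq\co X$ \emph{determines} $X$ if $\sim_S$ and $\sim_{\co X}$ agree on tuples from $X$.

\begin{lemma}\label{lem:cuts}
Let $X\subseteq M$.
\begin{enumerate}
\item[(a)] If $\rk(X)\le k$, then $X$ has a representing set of size at most $rk$ and a determining set of size at most $rk^2$.
\item[(b)] If a finite set $S$ determines $X$, then $\rk(X)$ is bounded in terms of $|S|$. Moreover, $\rk(\co X)$ is bounded in terms of $\rk(X)$.
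\item[(c)] If $P\subseteq X$, $S\subseteq\co X$ and $\rk(P,S)=\rk(X)<\infty$, then $P$ represents $X$ and $S$ determines $X$.
\item[(d)] If $E$ contains a set that determines $X$, then $\sim_E$ and $\sim_{E\cup\co X}$ agree on tuples from $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), pick a tuple in each class, and a distinguishing formula for each pair of classes of the same length. Item (b) holds because the signature is finite and a set representing $X$ determines $\co X$. Item (c) follows by counting classes. For (d), let $S\subseteq E$ determine $X$ and let $\bar x\sim_E\bar x'$. For every tuple $\bar e$ from $E\cap X$ we have $\bar x\bar e\sim_S\bar x'\bar e$, and hence $\bar x\bar e\sim_{\co X}\bar x'\bar e$.
\end{proof}

\subparagraph{Decompositions.}
Let $A\subseteq M$ be finite. A \emph{decomposition of $A$ in $M$} is a finite rooted tree, whose inner nodes have a left and a right child, with a possibly empty set $X_v\subseteq M$ at each node $v$. We require that the root carries $M$, that the set of an inner node is the disjoint union of the sets of its children, and that the set of a leaf contains at most one element of $A$. The \emph{rank} of $v$ is $\rk(X_v)$, and the \emph{width} is the largest rank of a node.

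A class has \emph{bounded width} if, for some $w$, each member has a decomposition in itself of width at most $w$. For graphs this bounds the rank-width, and hence the clique-width \cite{OS06}.

\subparagraph{Model theory.}
We assume familiarity with types, compactness and indiscernible sequences; see \cite{Sim15}. We write $\bar a\equiv_B\bar b$ for equality of first-order types over $B$. A countable structure $M$ is oligomorphic exactly when its automorphism group has finitely many orbits on each $M^k$. Its theory then has finitely many $k$-types, each isolated by a formula.

A structure is \emph{monadically dependent}, or monadically NIP, if every expansion of a model of its theory by unary predicates is NIP. A hereditary class $\C$ is monadically dependent if every structure with age included in $\C$ is. This agrees with the usual definition \cite[Theorem 1.1]{BL22}.

A formula $\varphi(\bar x,\bar y,z)$ \emph{pre-codes} in $N$ if there are tuples $\bar d_i$ for $i\in\QQ$ and elements $c_{st}$ for $s<t$ such that, whenever $s'<s<t<t'$,
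\begin{equation}\label{eq:precode}
N\models\varphi(\bar d_s,\bar d_t,c_{st})\wedge\neg\varphi(\bar d_{s'},\bar d_t,c_{st})\wedge\neg\varphi(\bar d_s,\bar d_{t'},c_{st}).
\end{equation}
Parameters of $\varphi$ can be absorbed into the tuples $\bar d_i$.

\begin{fact}[{\cite[Theorem 1.2]{BL22}}]\label{fact:precode}
If a hereditary class $\C$ is not monadically dependent, then an existential formula pre-codes in some structure whose age is included in $\C$.
\end{fact}

\begin{fact}[{\cite[Theorem 1.1]{BL21}, as corrected in \cite{BL24}}]\label{fact:DT}
The theory of an infinite monadically dependent structure is dp-minimal and has endless indiscernible triviality. Thus the following hold in its models, for sequences of finite tuples indexed by linear orders without endpoints.
\begin{itemize}
\item[(D)] If two sequences are indiscernible over each other and $b$ is an element, then one of them is indiscernible over $b$.
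\item[(T)] An indiscernible sequence that is indiscernible over each element of a set $B$ is indiscernible over $B$.
\end{itemize}
\end{fact}

\section{From Labels to Oligomorphic Structures}\label{sec:limit}

The hypothesis on two labels enters the proof of Theorem~\ref{thm:main} only through the following observation.

\begin{lemma}\label{lem:labels}
If $\C$ is wqo with labels $0<1$, then $\HC$ is wqo, and $\C$ is wqo with $k$ constants for every $k$.
\end{lemma}

\begin{proof}
For the first claim, label a substructure by $1$ and the other elements by $0$.

For the second, take a sequence $(A_n,\bar a_n)$ and give the label $1$ exactly to the entries of $\bar a_n$. After passing to a subsequence, all the $\bar a_n$ satisfy the same equalities, and there are embeddings $f_n\colon A_n\to A_{n+1}$ mapping the entries of $\bar a_n$ onto those of $\bar a_{n+1}$. Each composition $f_{n-1}\circ\dots\circ f_0$ thus induces a permutation of the positions of the distinct entries. If $n<m$ give the same permutation, then $f_{m-1}\circ\dots\circ f_n$ sends $\bar a_n$ to $\bar a_m$.
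\end{proof}

The passage from constants to $\omega$-categoricity goes back to Pouzet \cite{Pou72b,Pou24}. We include the proof, since we need it for classes that are not hereditary.

\begin{lemma}\label{lem:limit}
Let $\C$ be directed under embeddings and wqo with $k$ constants for every $k$. Then $\HC$ is the age of an oligomorphic structure $M$. Moreover, every tuple $\bar a$ of $M$ lies in a copy $B\subseteq M$ of a member of $\C$ such that every embedding $B\to M$ sends $\bar a$ into its own orbit.
\end{lemma}

\begin{proof}
The usual chain construction gives a countable $M$ of age $\HC$ that is existentially closed. This means that if $M\subseteq N$, $\Age(N)\subseteq\HC$ and $\bar a$ is a tuple of $M$, then every finite pointed structure that embeds into $(N,\bar a)$ embeds into $(M,\bar a)$.

Fix $k$. The $k$-pointed members of $\C$ form a finite union of directed sets. Let $D_1,\dots,D_p$ be the distinct maximal sets among their downward closures. They cover the $k$-pointed members of $\HC$. A directed set that is covered by finitely many downward closed sets lies in one of them. Hence each $D_i$ contains a pointed member $B_i$ of $\C$ that lies in no other $D_j$.

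For $\bar a\in M^k$, let $D(\bar a)$ consist of the finite pointed structures that embed into $(M,\bar a)$. It is directed, so it lies in some $D_i$. By directedness of $D_i$ and compactness, each member of $D_i$ embeds into $(N,\bar a)$ for some $N\supseteq M$ with $\Age(N)\subseteq\HC$. Therefore $D(\bar a)=D_i$. In particular, for each $j$ we have $D(\bar a)=D_j$ if and only if $B_j\in D(\bar a)$.

Suppose that $D(\bar a)=D(\bar a')$, and let $b\in M$. By the above, applied to $k+1$, the set $D(\bar ab)$ is characterised by one of its members $(B,\bar ee)$. As $(B,\bar e)\in D(\bar a')$, there is $b'$ with $(B,\bar ee)\in D(\bar a'b')$, and so $D(\bar ab)=D(\bar a'b')$. By back-and-forth, $\bar a$ and $\bar a'$ lie in the same orbit. Thus there are at most $p$ orbits on $M^k$, and the structures $B_i$ witness the last claim.
\end{proof}

\section{Bad Patterns in Hereditary Classes}\label{sec:bad}

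In this section we prove Theorem~\ref{thm:dep}. By Fact~\ref{fact:precode}, it suffices to find a bad sequence in $\Age(N)$ when a formula $\varphi=\exists\bar w\,\theta(\bar x,\bar y,z,\bar w)$, with $\theta$ quantifier-free, pre-codes in $N$.

Without labels we cannot mark the ends of a path. We build instead a long band that carries many large squares and cannot be severed by a cut of small rank. An embedding into a much longer band must then send most of every square to the same place, where there is not enough room.

\subsection{Squares}

Expand $N$ by a function sending $(\bar d_s,\bar d_t)$ to $c_{st}$, and by Skolem functions for $\bar w$. By Ramsey's theorem and compactness, we may assume that $(\bar d_i)_{i\in\QQ}$ is indiscernible in this expansion. This does not change $\Age(N)$. Ranks and embeddings always refer to the original signature.

The elements $c_{st}$ are now pairwise distinct. Indeed, if $c_{st}=c_{uv}$ and $s\notin\{u,v\}$, then $c_{s't}=c_{uv}=c_{st}$ for $s'$ slightly smaller than $s$, contradicting \eqref{eq:precode}. The case $t\notin\{u,v\}$ is symmetric.

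Let $U$ be a finite interval of integers. Its \emph{core} consists of the entries of the $\bar d_i$ and of the elements $c_{st}$, with all indices in $U$. Let $H(U)$ be the core together with the values of the Skolem functions on tuples from the core. Each element of $H(U)$ has an \emph{expression}: a term from a fixed finite set, applied to tuples $\bar d_i$ with $i\in U$. Hence $|H(U)|\le e(|U|)$ for some function $e$. If $H(U)\subseteq A\subseteq N$, then $\varphi$ has the same truth value in $A$ and in $N$ on tuples from the core.

A \emph{square of side $m$ in $U$} is a set $\{c_{st}:s\in R,\ t\in R'\}$, where $R<R'$ are disjoint subintervals of $U$ of size $m$.

\begin{lemma}\label{lem:square}
For every $k$ there is $h(k)$ with the following property. Let $H(U)\subseteq A\subseteq N$, and let $Z$ have rank at most $k$ in $A$. Then every square of side at least $h(k)$ in $U$ has at least three quarters of its elements in one of $Z$ and $A\setminus Z$.
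\end{lemma}

We call this part the \emph{major part} for the square.

\begin{proof}
The \emph{profile} of a tuple $\bar u$ from $Z$ is the set of $\sim_{A\setminus Z}$-classes of the tuples $\bar u\bar v$ with $\bar v\in Z^{\le|\bar w|}$. Consider an instance of $\varphi$ whose arguments are entries of $\bar u$ and elements of $A\setminus Z$. Its truth value in $A$ is unchanged when $\bar u$ is replaced by a tuple with the same profile, because the witnesses lying in $Z$ can be replaced as well. Profiles of tuples from $A\setminus Z$ are defined symmetrically. By Lemma~\ref{lem:cuts}(b), the number of profiles of tuples of a given length is bounded in terms of $k$.

Let the square be given by $R<R'$. Fix $t,t'\in R'$, and consider the indices $s\in R$ with $c_{st}\notin Z$ and $c_{st'}\in Z$. For each of them, record which positions of the tuple $\bar e_s=\bar d_s\bar d_t\bar d_{t'}$ lie in $Z$, and the profiles of its two parts. Suppose that $s'<s$ have the same record. Let $\bar d^*$ agree with $\bar d_{s'}$ on the positions lying in $Z$, and with $\bar d_s$ on the others. Then
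\[
\varphi(\bar d_s,\bar d_t,c_{st})\ \Rightarrow\ \varphi(\bar d^*,\bar d_t,c_{st})\ \Rightarrow\ \varphi(\bar d^*,\bar d_{t'},c_{st'})\ \Rightarrow\ \varphi(\bar d_{s'},\bar d_{t'},c_{st'}).
\]
The first step replaces the part of $\bar e_s$ inside $Z$ by that of $\bar e_{s'}$. The second is indiscernibility in $N$. The third replaces the part of $\bar e_s$ outside $Z$ by that of $\bar e_{s'}$. The conclusion contradicts \eqref{eq:precode}.

View the square as a matrix coloured by membership in $Z$. We have shown that any two columns differ in at most $g$ places, where $g$ depends only on $k$. Symmetrically, the same holds for rows. Choose cells $(s,t)$ and $(s',t')$ independently and uniformly. Comparing both with $(s,t')$ shows that their colours differ with probability at most $2g/m$, where $m$ is the side. The proportion $p\le1/2$ of the rarer colour therefore satisfies $p\le2p(1-p)\le2g/m$. Take $h(k)=8g$.
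\end{proof}

\subsection{Building a Bad Sequence}

\begin{proof}[Proof of Theorem~\ref{thm:dep}]
We use integers $W\le L$ and $q$, to be chosen below. For $n>2L$, the \emph{wide} intervals are $(jn,jn+2L]$ for $0\le j<q$, and the \emph{narrow} intervals are the subintervals of $(0,qn]$ of size $2W$. Let $A_n$ be the union of the sets $H(U)$ over all wide and narrow $U$.

Fix for each element of $A_n$ an expression with indices in one such interval, and call its least index the \emph{position} of the element. Let $Z_t$ be the set of elements of position at most $t$. An integer $t\in[0,qn]$ is \emph{admissible} if no wide interval contains both $t$ and $t+1$. For admissible $t$ we have two bounds.
\begin{itemize}
\item[(i)] Elements of $Z_t$ have all indices below $t+2W$, and the other elements have all indices above $t$. By indiscernibility, the class of a tuple from $Z_t$ over $A_n\setminus Z_t$ depends only on its terms and on the order type of its indices over $\{t,\dots,t+2W\}$. So $Z_t$ has rank at most some $k_1(W)$ in $A_n$.
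\item[(ii)] Suppose that $B\subseteq A_n$ has no element with position in $(t-2W,t]$. Then elements of $B\cap Z_t$ have all indices at most $t$. So $B\cap Z_t$ has rank at most some $k_0$ in $B$, and $k_0$ does not depend on $W$.
\end{itemize}
Neither bound depends on $L$, $q$ or $n$. Choose $W\ge\max(4,h(k_0))$. Next choose a multiple $L$ of $W$ with $L\ge h(k_1(W))$ and $L^2/2>e(2W)$. Finally choose $q$ with $qL^2/2>e(2L+2W)$.

Let $\Gamma_0,\dots,\Gamma_{q-1}\subseteq A_n$ be the squares of side $L$ in the wide intervals. They are pairwise disjoint. We claim that if $Z$ has rank at most $k_0$ in $A_n$, then they all have the same major part. Lemma~\ref{lem:square} applies to all squares of side $W$ in wide or narrow intervals. If two of these differ by shifting $R$ and $R'$ by at most one, they share at least $(W-1)^2>W^2/2$ elements, and so have the same major part. All these squares are connected by such shifts, and they tile each $\Gamma_j$. This proves the claim.

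Now suppose that $f\colon A_n\to A_{n'}$ is an embedding and that $n'>2L+2W(|A_n|+1)$. From here on, positions and the sets $Z_t$ refer to $A_{n'}$. For admissible $t$, the set $Z_t$ contains at most one quarter or at least three quarters of $f(\Gamma_j)$, by (i) and Lemma~\ref{lem:square} applied to $f^{-1}(Z_t)$. Hence the proportion jumps between two consecutive admissible integers $t<t'$, and at least $L^2/2$ elements of $f(\Gamma_j)$ have their position in $V_j=(t,t']$.

A single position outside the wide intervals carries at most $e(2W)$ elements, so $V_j$ is a wide interval. A wide interval carries at most $e(2L+2W)$ elements, so $V_i\ne V_j$ for some $i,j$. Since $n'$ is large, there is an admissible $t$ between $V_i$ and $V_j$ such that $f(A_n)$ has no element with position in $(t-2W,t]$. By (ii), $f^{-1}(Z_t)$ has rank at most $k_0$ in $A_n$. But it gives different major parts for $\Gamma_i$ and $\Gamma_j$, contradicting the claim.

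Thus a sufficiently sparse subsequence of $(A_n)$ is bad.
\end{proof}

\section{Bounded Width}\label{sec:width}

The aim of this section is the following result.

\begin{proposition}\label{prop:width}
Let $M$ be oligomorphic and monadically dependent. There is $w$ such that every finite $A\subseteq M$ has a decomposition in $M$ of width at most $w$.
\end{proposition}

We may assume that $M$ is infinite. We work in a sufficiently saturated and homogeneous elementary extension $\MM$, where (D) and (T) hold.

\subsection{Singular Points}

Let $I=(a_i)_{i\in\RR}$ be an indiscernible sequence of distinct elements. A real $t$ is a \emph{singular point} of an element $b$, for $I$, if there is no open interval $U\ni t$ such that $(a_i)_{i\in U}$ is indiscernible over $b$. For instance, the only singular point of $a_i$ is $i$. The next lemma is a known property of monadically dependent theories \cite{Blu11,BL21}.

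\begin{lemma}\label{lem:singular}
Every element has at most one singular point. For every set $B$, the type of $(a_{i_1},\dots,a_{i_n})$ over $B$ depends only on the order type of $(i_1,\dots,i_n)$ over the singular points of the elements of $B$.
\end{lemma}

\begin{proof}
Disjoint open intervals of $I$ are indiscernible over each other, so (D) gives the first claim. For finite $E$, property (T) shows that the type of $a_i$ over $E$ is locally constant in $i$ away from the singular points of the elements of $E$. It is therefore constant on each interval that avoids them. For the second claim we may assume that $B$ is finite. We then move the indices one at a time, taking for $E$ the set $B$ together with the other entries.
\end{proof}

The key point is that a singular point can be detected with a bounded number of elements of $I$.

\begin{lemma}\label{lem:seven}
If all increasing $7$-tuples from $I$ have the same type over an element $b$, then $I$ is indiscernible over $b$.
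\end{lemma}

\begin{proof}
Suppose not. Then $b$ has a singular point, say $0$.

The elements $a_{-1},a_0,a_1$ do not all have the same type over $\{b\}\cup\{a_i:|i|>1\}$. Otherwise, using Lemma~\ref{lem:singular}, we could move the indices of any increasing tuple across $0$, one at a time, without changing its type over $b$. So there are $u,v\in\{-1,0,1\}$, a tuple $\bar e$ of distinct elements of $\{a_i:|i|>1\}$, and a formula
\[
\chi(\bar y)=\psi(a_u,b,\bar y)\wedge\neg\psi(a_v,b,\bar y)
\]
that holds of $\bar e$. Call a tuple from $I$ \emph{similar} to $\bar e$ if its indices have the same order type over $\{-1,0,1\}$. By Lemma~\ref{lem:singular}:
\begin{itemize}
\item[(A)] $\chi$ holds of every tuple similar to $\bar e$.
\end{itemize}

The sequence $I_{>0}$ is indiscernible over $b$, and some automorphism fixing $b$ sends $(a_1,\dots,a_7)$ to $(a_{-3},\dots,a_3)$. Reindexing the image of $I_{>0}$, we obtain a sequence $I'=(a'_i)_{i\in\RR}$ of the same type as $I$, indiscernible over $b$, with $a'_j=a_j$ for the integers $-3\le j\le3$. By Lemma~\ref{lem:singular} for $I'$:
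\begin{itemize}
\item[(B)] $\chi$ fails on every tuple whose entries have no singular point for $I'$ in $[-1,1]$.
\end{itemize}

By (A) and (B), the sets $I_{<-1}$ and $I_{>1}$ cannot both contain infinitely many elements with no singular point for $I'$ in $[-1,1]$. By symmetry, we may assume that all elements of a cofinite set $E\subseteq I_{>1}$ have such a singular point. Then $I'_{>1}$ is indiscernible over $E$, and in particular $a_2\equiv_E a_3$.

Take in $E$ increasing tuples $\bar x$ and $\bar z$ with indices in $(1,2)$ and $(3,\infty)$ respectively, and an element $y$ with index in $(2,3)$. Then $\bar x\,a_2\,y\,\bar z\equiv\bar x\,a_3\,y\,\bar z$. So the type of an increasing tuple is invariant under adjacent transpositions, and both $I$ and $I'$ are indiscernible \emph{sets}. By NIP, every definable set meets an indiscernible set in a finite or cofinite subset. Let $p$ be the type over $\MM$ consisting of the formulas that hold for cofinitely many elements of $I$, and define $p'$ likewise from $I'$.

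We show that $p=p'$. For some $s\in\{2,3\}$, uncountably many elements of $I'_{>3}$ do not have $s$ as a singular point for $I$. Choose $d_1,d_2,\dots$ among them with decreasing indices. By Lemma~\ref{lem:singular}, over any finite subset of $E\cup\{d_1,d_2,\dots\}$, all $a_i$ with $i$ near $s$ have the same type. So $a_s$ realises $p$ over this set. Since $I'_{>1}$ is indiscernible over $E$, the elements $d_n$ and $a_s$ have the same type over $E\cup\{d_1,\dots,d_{n-1}\}$. Thus $d_n$ realises $p$ over that set. By induction, $E\cup\{d_1,d_2,\dots\}$ is an indiscernible set. It has infinite intersection with both $I$ and $I'$, so $p=p'$.

Let $n=|\bar e|$. Choose $c_1,\dots,c_n$ such that $c_j$ realises $p$ over $I\cup I'\cup\{b,c_1,\dots,c_{j-1}\}$. We can replace $c_n$, then $c_{n-1}$, and so on, by elements of $I$ without changing the truth value of $\chi$, with cofinitely many choices at each step. In this way we can reach a tuple similar to $\bar e$, so $\chi(\bar c)$ holds by (A). As $p=p'$, we can also reach a tuple from $I'_{>1}$, so $\chi(\bar c)$ fails by (B). This is a contradiction.
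\end{proof}

\subsection{Cuts of Finite Rank}

\begin{lemma}\label{lem:finite-rank}
The set $X$ of elements over which $I$ is not indiscernible has finite rank in $\MM$.
\end{lemma}

\begin{proof}
By (T), the sequence $I$ is indiscernible over $\co X$. Suppose that the rank is infinite. Then the truth table of some atomic formula $\alpha(\bar x,\bar y)$, with $\bar x$ ranging over $X$ and $\bar y$ over $\co X$, has infinitely many distinct rows. It therefore has infinitely many distinct columns, given by tuples $\bar b_0,\bar b_1,\dots$ from $\co X$.

Let $X_0\subseteq X$ be the set of elements over which two increasing $7$-tuples from $a_1,\dots,a_{14r}$ have different types. There are finitely many $8$-types, so $X_0$ is definable over $I$. Let $\delta(\bar y,\bar y')$ say that $\alpha(\bar x,\bar y)$ and $\alpha(\bar x,\bar y')$ differ for some tuple $\bar x$ from $X_0$.

For $m<n$, some tuple $\bar x$ from $X$ distinguishes $\bar b_m$ from $\bar b_n$. By Lemma~\ref{lem:seven}, at most $14r$ elements of $I$ witness that its entries lie in $X$. An automorphism fixing $\bar b_m\bar b_n$ sends these elements, in order, into $\{a_1,\dots,a_{14r}\}$. It sends $\bar x$ into $X_0$, so $\delta(\bar b_m,\bar b_n)$ holds.

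By Ramsey's theorem and compactness, there is a sequence $J=(\bar b'_j)_{j\in\QQ}$, indiscernible over $I$, whose increasing tuples satisfy every formula over $I$ that holds of all increasing tuples from $(\bar b_n)$. Then $I$ is indiscernible over $J$, and $\delta(\bar b'_0,\bar b'_1)$ holds. So $J$ is not indiscernible over $X_0$, and by (T) it is not indiscernible over some $x\in X_0$. Neither is $I$, which contradicts (D).
\end{proof}

We return to $M$. For $X\subseteq M$, let $\mu(X)$ be the least size of a set determining $X$ in $M$.

\begin{lemma}\label{lem:separate}
There is $n\ge1$ such that every $S\subseteq M$ of size $n$ admits a set $Z\subseteq M$ with $\mu(Z)<|S\setminus Z|$ and $\mu(\co Z)<|S\cap Z|$.
\end{lemma}

\begin{proof}
Suppose that there is a counterexample $S_n$ for every $n$. Ramsey's theorem and compactness give an indiscernible sequence $I=(a_i)_{i\in\RR}$ of distinct elements such that every formula satisfied by a tuple from $I$ is satisfied by a tuple from some $S_n$. Lemma~\ref{lem:finite-rank}, applied to $I_{>0}$, gives a set $X$ of finite rank that contains $I_{>0}$ and avoids $I_{<0}$.

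By Lemma~\ref{lem:cuts}, there is $k$ such that $\mu(Z),\mu(\co Z)<k$ whenever the rank of $Z$ in $M$ is at most the rank of $X$ in $\MM$. Since types are isolated, some automorphism $g$ of $\MM$ sends $a_{-k},\dots,a_{-1},a_1,\dots,a_k$ into some $S_n$. Then $Z=M\cap g(X)$ contradicts the choice of $S_n$.
\end{proof}

We conclude by the usual argument for building a decomposition in the absence of large well-linked sets (compare \cite{OS06}), with determining sets in place of bases.

\begin{proof}[Proof of Proposition~\ref{prop:width}]
Take $n$ from Lemma~\ref{lem:separate}. Starting from $M$, we split sets while maintaining $\mu\le n$. This bounds the width by Lemma~\ref{lem:cuts}(b). Consider a set $X$ with $|X\cap A|\ge2$, and a smallest set $S$ determining it.

If $|S|<n$, split $X$ into $\{a\}$ and $X\setminus\{a\}$ for some $a\in X\cap A$. The first part is determined by $\emptyset$. The second is determined by $S\cup\{a\}$, by Lemma~\ref{lem:cuts}(d).

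If $|S|=n$, take $Z$ from Lemma~\ref{lem:separate}, and split $X$ into $X\cap Z$ and $X\setminus Z$. Let $S'$ be a smallest set determining $Z$. Suppose that two tuples from $X\cap Z$ are equivalent over $(S\cap Z)\cup S'$. By Lemma~\ref{lem:cuts}(d) for $Z$, they are equivalent over $S\cup\co Z$. By the same lemma for $X$, they are equivalent over $\co X\cup\co Z$. Hence
\[
\mu(X\cap Z)\le|S\cap Z|+\mu(Z)<n,
\]
and symmetrically $\mu(X\setminus Z)<n$.

In both cases the pair $(|X\cap A|,\mu(X))$ decreases lexicographically, so the process terminates.
\end{proof}

\section{From Decompositions to Well-Quasi-Orders}\label{sec:wqo}

Paths show that bounded width does not imply $\forall$-wqo. The missing condition is that connectivity has small witnesses. We say that disjoint sets $P$ and $S$ are \emph{$s$-separable} in a structure if some set of rank at most $s$ in that structure contains $P$ and avoids $S$. This property passes to substructures containing $P\cup S$.

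\begin{definition}
A structure $M$ is \emph{$(w,\lambda)$-local} if the following holds for all $s\le w$ and all disjoint $P,S\subseteq M$ of size at most $rw^2$. If $P$ and $S$ are $s$-separable in every substructure obtained by adding at most $\lambda$ elements to $P\cup S$, then they are $s$-separable in $M$.
\end{definition}

\begin{lemma}\label{lem:local}
If $M$ is oligomorphic, then for every $w$ it is $(w,\lambda)$-local for some $\lambda$.
\end{lemma}

\begin{proof}
An inequality $\rk(Z)>s$ is witnessed by finitely many elements. By compactness of $2^M$, finite sets that are not $s$-separable in $M$ are therefore not $s$-separable in some finite substructure. Only finitely many orbits of pairs $(P,S)$ need to be considered.
\end{proof}

The rest of this section proves the following proposition.

\begin{proposition}\label{prop:wqo}
Fix $w$ and $\lambda$. Suppose that every $A\in\C$ has a decomposition of width at most $w$ in some $(w,\lambda)$-local structure containing it. Then $\C$ is orderably $\forall$-wqo.
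\end{proposition}

\subsection{Linked Decompositions}

Linked decompositions were introduced by Thomas \cite{Tho90}, and constructed for symmetric submodular functions by Geelen, Gerards and Whittle \cite{GGW02}. We adapt the latter construction, with the next lemma in place of submodularity.

\begin{lemma}\label{lem:uncross}
Let $X$ and $U$ have finite rank.
\begin{enumerate}
\item[(a)] If $U\cap X$ represents $X$, then $\rk(U\cup X)\le\rk(U)$, and equality implies $\rk(U\cap X)\le\rk(X)$.
\item[(b)] If $\co{U\cup X}$ determines $X$, then $\rk(U\cap X)\le\rk(U)$, and equality implies $\rk(U\cup X)\le\rk(X)$.
\item[(c)] If $X\setminus U$ represents $X$, then $\rk(U\setminus X)\le\rk(U)$, and equality implies $\rk(X\setminus U)\le\rk(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the part of a tuple lying in $X$ can be replaced by a tuple from $U\cap X$, so $\rk(U\cup X)=\rk(U,\co{U\cup X})$. In (b), Lemma~\ref{lem:cuts}(d) gives $\rk(U\cap X)=\rk(U\cap X,\co U)$. In (c), parameters from $X$ can be replaced by parameters from $X\setminus U$, so $\rk(U\setminus X)=\rk(U\setminus X,\co U)$. Monotonicity now gives the first inequality of each item.

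By Lemma~\ref{lem:cuts}(c), equality implies respectively that $\co{U\cup X}$ determines $U$, that $U\cap X$ represents $U$, and that $U\setminus X$ represents $U$. Apply respectively the first inequalities of (b), (a) and (c), with $U$ and $X$ exchanged.
\end{proof}

Let $u$ be a descendant of $v$ in a decomposition, and let $s=\rk(X_u,\co{X_v})$. Every set $Z$ with $X_u\subseteq Z\subseteq X_v$ has rank at least $s$. The decomposition is \emph{linked} if, for all such $u$ and $v$, whenever some such $Z$ has rank $s$, so does some node of the path from $u$ to $v$, endpoints included.

\begin{lemma}\label{lem:linked}
If $A$ has a decomposition in $M$ of width at most $w$, then it has a linked one of width at most $w$.
\end{lemma}

\begin{proof}
An \emph{item} is a node or an edge of the tree. The \emph{weight} of a node is its rank, and the weight of an edge is the smaller rank of its ends. Among the decompositions of width at most $w$, minimise the number of items of weight $w$, then the number of items of weight $w-1$, and so on.

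Suppose that $u$, $v$, $s$ and $Z$ show that this decomposition is not linked. Then all nodes of the path from $u$ to $v$ have rank greater than $s$. A \emph{side node} is a descendant of $v$ that is incomparable with $u$. Among the sets of rank $s$ between $X_u$ and $X_v$, choose $Z$ to split as few side nodes as possible, where $Z$ \emph{splits} $t$ if $X_t$ meets both $Z$ and $\co Z$. By Lemma~\ref{lem:cuts}(c), the set $X_u$ represents $Z$ and $\co{X_v}$ determines $Z$.

We build a new decomposition. Replace the subtree at $u$ by a copy of the subtree at $v$, in which each node $t$ carries $X_t\cap Z$. We call these nodes the \emph{lower copies}. In the original tree, give $X_t\cup Z$ to each node $t$ of the path, and $X_t\setminus Z$ to each side node $t$. We call these the \emph{upper copies}. The upper copy of $u$ and the lower copy of $v$ are the same node, which carries $Z$. The upper copy of $v$ still carries $X_v$, and nothing changes outside its subtree. Each item of the old subtree at $v$ now has one or two copies. We claim:
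\begin{itemize}
\item[($*$)] No copy is heavier than its original. If one copy has the weight of the original, then the other, if there is one, has weight at most $s$.
\end{itemize}
For proper descendants of $u$ this is clear. For nodes of the path it is Lemma~\ref{lem:uncross}(a,b), with $X=Z$ and $U=X_t$. A side node that is not split has one unchanged copy and one empty copy, of rank $1\le s$. For a side node $t$ that is split, both copies are strictly lighter by Lemma~\ref{lem:uncross}(b,c). Indeed, equality would give rank $s$ to $Z\cup X_t$ or to $Z\setminus X_t$, and these sets split fewer side nodes than $Z$. Finally, ($*$) for an edge follows from ($*$) for an end of least rank.

Next, some item of the path has two strictly lighter copies. If no node of the path does, then by ($*$) each of them has exactly one copy of weight greater than $s$. This is the lower copy for $u$ and the upper copy for $v$. So some edge of the path joins nodes of the two kinds, and both copies of that edge have weight at most $s$.

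Let $k>s$ be the largest weight of an item all of whose copies are strictly lighter. By ($*$), the number of items of each weight greater than $k$ is unchanged, and the number of items of weight $k$ decreases. This contradicts minimality.
\end{proof}

\subsection{Levels}

The next proof uses the fact that a small witness misses one of many consecutive parts. This idea also appears in \cite{DL26} and \cite{DMT26}.

\begin{lemma}\label{lem:tight}
Let $M$ be $(w,\lambda)$-local and $s\le w$. Let $X_0\subseteq\dots\subseteq X_{\lambda+1}$ have rank at most $w$, and suppose that $\rk(X_i,\co{X_{i+1}})\le s$ for all $i\le\lambda$. Then some $Z$ with $X_0\subseteq Z\subseteq X_{\lambda+1}$ has rank at most $s$.
\end{lemma}

\begin{proof}
Choose $P$ representing $X_0$ and $S$ determining $X_{\lambda+1}$, both of size at most $rw^2$. A set $B$ obtained by adding at most $\lambda$ elements to $P\cup S$ misses some $X_{i+1}\setminus X_i$, and then $B\cap X_i$ has rank at most $s$ in $B$. By locality, some $Z_0$ of rank at most $s$ in $M$ contains $P$ and avoids $S$. By Lemma~\ref{lem:uncross}(a) and then (b), the set $Z=(Z_0\cup X_0)\cap X_{\lambda+1}$ has rank at most $s$.
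\end{proof}

For a node $v$, let $\Lambda_v$ be the set of $\sim_{\co{X_v}}$-classes in $X_v^{\le r}$. If $u$ is a descendant of $v$, inclusion induces a map $\pi_{uv}\colon\Lambda_u\to\Lambda_v$, whose image has size $\rk(X_u,\co{X_v})$. These maps compose along branches.

When the nodes of a tree have \emph{levels} in a chain, we write $u\trianglelefteq v$ if $u$ is a descendant of $v$, both have the same level, and no node between them has a smaller level.

\begin{lemma}\label{lem:levels}
Consider a linked decomposition of width at most $w$ in a $(w,\lambda)$-local structure. One can assign levels from a finite chain depending only on $w$ and $\lambda$, and number each $\Lambda_v$ by $1,\dots,\rk(X_v)$, so that $\pi_{uv}$ preserves numbers whenever $u\trianglelefteq v$.
\end{lemma}

\begin{proof}
Let $u$ have rank $k$. If the closest proper ancestor of $u$ of rank at most $k$ exists and has rank exactly $k$, denote it by $u^+$. Call $u$ \emph{lossy} if $u^+$ is defined and $\pi_{uu^+}$ is not a bijection. Let $\ell(u)$ be the number of lossy nodes in the sequence $u,u^+,u^{++},\dots$

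We claim that $\ell(u)$ is bounded in terms of $w$ and $\lambda$. If $x$ comes before $y$ among these lossy nodes, then $\rk(X_x,\co{X_y})<k$. If there are too many of them, Ramsey's theorem gives $\lambda+2$ on which this number has a constant value $s<k$. By Lemma~\ref{lem:tight} and linkedness, the path from the first to the last contains a node of rank $s$. But all nodes of that path have rank at least $k$. This proves the claim.

Give $u$ the level $(\rk(X_u),\ell(u))$, ordered lexicographically. Number the sets $\Lambda_u$ from the root downwards, so that $\pi_{uu^+}$ preserves numbers whenever it is a bijection. If $u\trianglelefteq v$, then $v$ occurs in the sequence $u,u^+,\dots$, and no earlier node of this sequence is lossy. So $\pi_{uv}$ preserves numbers.
\end{proof}

\subsection{Using Minimal Bad Sequences}

We need a form of the lemma on trees of Robertson and Seymour \cite{RS90}; see also \cite{GGW02}. It plays the role of the gap embedding in \cite{DL26}.

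\begin{lemma}\label{lem:trees}
Let $F$ be a disjoint union of finite rooted trees with levels in a finite chain, and let $\preceq$ be a quasi-order on its nodes. Suppose that:
\begin{enumerate}
\item[(a)] $u\trianglelefteq v$ implies $u\preceq v$;
\item[(b)] the set of leaves is wqo;
\item[(c)] a set of inner nodes is wqo whenever the set of their children is.
\end{enumerate}
Then the set of all nodes is wqo.
\end{lemma}

\begin{proof}
We use induction on the number of levels taken by inner nodes. If there are none, (b) applies. Otherwise let $V$ be the set of inner nodes of the least such level. If $V$ is wqo, delete the edges from $V$ to its children, so that its members become leaves, and apply the induction hypothesis.

Suppose that $V$ is not wqo. Choose a bad sequence $v_0,v_1,\dots$ in $V$, taking each $v_i$ in turn of least possible height. Let $F'$ be the forest of proper descendants of the $v_i$. We claim that $V\cap F'$ is wqo. Otherwise it contains a bad sequence $u_0,u_1,\dots$, with $u_j$ a proper descendant of $v_{i_j}$. Passing to a tail, we may assume that $i_0\le i_j$ for all $j$. By (a) and the choice of $V$, we have $u_j\preceq v_{i_j}$. So $v_0,\dots,v_{i_0-1},u_0,u_1,\dots$ is bad, contradicting the choice of $v_{i_0}$.

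The argument of the first paragraph now shows that $F'$ is wqo. By (c), so is $\{v_0,v_1,\dots\}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wqo}]
For each $A\in\C$, fix a linked decomposition with levels and numbers, using Lemmas~\ref{lem:linked} and~\ref{lem:levels}. Order $A$ by the left-to-right order of the leaves. This order does not depend on any labelling.

Take a sequence of members of $\C$ labelled by a wqo $Q$, and let $F$ be the disjoint union of their decompositions. For a node $v$ in the decomposition of $A$, let $A_v=A\cap X_v$. Write $u\preceq v$ if there is an embedding $f\colon A_u\to A_v$ of ordered labelled structures such that, for each $\bar x\in A_u^{\le r}$, the class of $\bar x$ in $\Lambda_u$ and the class of $f(\bar x)$ in $\Lambda_v$ have the same number.

We check the hypotheses of Lemma~\ref{lem:trees}. For (a), use the inclusion map. For (b), a leaf is described by at most one label and one of finitely many choices of further data.

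For (c), let $v$ be an inner node. A tuple from $X_v$ interleaves a tuple from the left child with a tuple from the right child. Its class depends only on the interleaving and on the classes of the two parts, since the parts can be replaced one after the other. The \emph{table} of $v$ records this operation on numbers, together with the atomic type of each class in $\Lambda_v$. There are finitely many tables. In an infinite sequence of inner nodes whose children are wqo, we can therefore find $u$ before $v$ with the same table, and with both the left children and the right children related by $\preceq$. The union of the two embeddings respects the order and the labels. It preserves numbers, hence atomic types. So $u\preceq v$.

By Lemma~\ref{lem:trees}, the roots are wqo. Thus the given sequence of ordered labelled structures is not bad.
\end{proof}

\section{Structural Characterisations}\label{sec:char}

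We can now prove the remaining statements of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implications $\ref{it:order}\Rightarrow\ref{it:all}\Rightarrow\ref{it:two}\Rightarrow\ref{it:chain}$ are immediate. So is $\ref{it:all}\Rightarrow\ref{it:const}$, since finitely many labels can describe a substructure and $k$ constants.

Assume item~\ref{it:chain} or item~\ref{it:const}. Using Lemma~\ref{lem:labels} in the first case, we see that $\HC$ is wqo, and that it is the hereditary closure of a class that is wqo with $k$ constants for every $k$. Split that class into finitely many directed classes. By Lemma~\ref{lem:limit}, $\HC$ is a finite union of ages of oligomorphic structures. These are monadically dependent by Theorem~\ref{thm:dep}, so item~\ref{it:ages} holds.

Assume item~\ref{it:ages}. Proposition~\ref{prop:width} and Lemma~\ref{lem:local} give $w$ and $\lambda$ that work for all of the finitely many structures. Proposition~\ref{prop:wqo} then gives item~\ref{it:order}.
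\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:width}]
Intersecting a decomposition of $A$ in $M$ with $A$ does not increase its width, so Proposition~\ref{prop:width} gives bounded width. After deleting empty nodes and suppressing nodes with one child, a structure of size $n\ge1$ has a decomposition with $2n-1$ nodes. Number the classes arbitrarily. The structure is determined by the tree, its tables and a bounded amount of data at each leaf, which gives the bound $2^{O(n)}$.

If $M$ is monadically dependent, its age is therefore $\forall$-wqo and has at most exponential growth. If it is not, its age is not wqo by Theorem~\ref{thm:dep}. It also has $\Omega(\lfloor n/k\rfloor!)$ members of size $n$ for some $k$, as does every hereditary class that is not monadically dependent \cite[Theorem 1.3]{BL22}.
\end{proof}

As in \cite{DL26}, an $\mathsf{MSO}$-interpretation consists of formulas that select a set of finite labelled binary trees, select a set of leaves as the domain, and define each relation on that domain.

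\begin{proof}[Proof of Theorem~\ref{thm:decide}]
Let $\C$ be the image. With an extra label on the leaves, we obtain an interpretation whose image is $\HC$. Translate the formulas defining the relations into deterministic bottom-up tree automata. Let $X_v$ be the set of elements below a node $v$. The class of a tuple from $X_v$ depends only on its equalities and on the states reached at $v$ under all partial assignments of its entries to the variables. So we can compute $w$ such that each member of $\HC$ has a decomposition in itself of width at most $w$.

Let $A\in\HC$, let $s\le w$, and let $P,S\subseteq A$ be disjoint sets of size at most $rw^2$. Call $(A,P,S,s)$ \emph{critical} if $P$ and $S$ are not $s$-separable in $A$, but are $s$-separable in $A\setminus\{a\}$ for every $a\notin P\cup S$. For fixed $s$, $|P|$ and $|S|$, non-isomorphic critical tuples are incomparable as labelled structures. So their sizes are bounded if $\C$ is $\forall$-wqo. Conversely, if their sizes are at most $\lambda$, then each member of $\HC$ is $(w,\lambda)$-local, and Proposition~\ref{prop:wqo} applies.

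Criticality is expressible in $\mathsf{MSO}$, so the trees encoding critical tuples form an effectively regular language. Reading their leaves, and erasing those outside $A$, gives a context-free language. It remains to test whether this language is finite, which is decidable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
Lemma~\ref{lem:labels} holds for any signature. In particular $\HC$ is wqo, so it has finitely many structures of each size up to isomorphism. We may assume that $\C$ is directed. The class $\HC$ is countable and the condition $\Age(N)\subseteq\HC$ is first-order axiomatisable, so the proof of Lemma~\ref{lem:limit} applies. Let $M$ be the resulting structure.

We claim that there is $k$ such that two elements of $M$ with different types over a finite set $E$ have different types over a subset of $E$ of size at most $k$. Otherwise there are elements $b_n,b'_n$ and inclusion-minimal sets $E_n$ over which their types differ, with $2\le|E_0|<|E_1|<\cdots$. By minimality, $b_n,b'_n\notin E_n$. Take $B_n\supseteq E_n\cup\{b_n,b'_n\}$ as in the last claim of Lemma~\ref{lem:limit}. Label $b_n$ and $b'_n$ by $2$, the set $E_n$ by $1$, and the rest by $0$. For some $n<m$ there is a labelled embedding $B_n\to B_m$. It maps $\{b_n,b'_n\}$ onto $\{b_m,b'_m\}$ and $E_n$ onto a proper subset of $E_m$, and it agrees with an automorphism on these elements. This contradicts the minimality of $E_m$.

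By induction on length, the orbit of a tuple is thus determined by the orbits of its subtuples of length at most $k+1$. Let $M'$ have the domain of $M$ and one relation for each orbit on $M^{k+1}$. Its signature is finite, it is oligomorphic, and every isomorphism between its finite substructures extends to an automorphism of $M$.

The age of $M'$ is wqo. To see this, enlarge each finite set to a structure $B$ as in Lemma~\ref{lem:limit}, and label the set by $1$ and the rest of $B$ by $0$. By Theorems~\ref{thm:dep} and~\ref{thm:main}, $\Age(M')$ is orderably $\forall$-wqo. Choosing a copy in $M$ of each member of $\C$ shows that $\C$ is too.
\end{proof}

\section{Concluding Remarks}\label{sec:concl}

Over a finite signature, all the labelled notions in Theorem~\ref{thm:main} coincide, and paths show that the number of labels cannot be lowered. We leave three related questions open.

First, item~\ref{it:const} of Theorem~\ref{thm:main} allows any finite number of constants, whereas Dumas and Lopez conjecture that two constants suffice for hereditary graph classes. By Theorem~\ref{thm:dep}, a counterexample would be monadically dependent.

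Second, we have not shown that every hereditary class that fails to be $2$-wqo existentially transduces all finite paths. This is proved in \cite{DL26} for graphs of bounded clique-width.

Third, over infinite signatures we need three labels. Two would suffice, and the conjecture of Braunfeld and Laskowski would follow in full, if every monadically dependent $\omega$-categorical structure were interdefinable with a homogeneous structure over a finite relational signature.

\end{document}
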